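\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\A{\mathbf{A}}
\def\Qbar{\overline{\Q}}
\def\Zbar{\overline{\Z}}
\def\Fbar{\overline{\F}}
\def\rbar{\overline{r}}
\def\rhobar{\overline{\rho}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\Lie{\mathrm{Lie}}
\def\cores{\mathrm{cor}}
\def\rec{\mathrm{rec}}
\def\g{\mathfrak{g}}
\def\gl{\mathfrak{gl}}
\def\LG{{}^{L}G}
\def\cE{\mathcal{E}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}

\begin{document}

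\title[Automorphic compatible systems of type $E_6$]{Automorphic Compatible Systems of Type $E_6$ with Little or No Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Serre~\cite{Ser94} asked whether exceptional groups occur as Galois groups of motives. Dettweiler and Reiter~\cite{DR} realized $G_2$, Yun~\cite{Yun} realized $E_7$ and $E_8$, and Patrikis~\cite{Pat} found geometric Galois representations of every exceptional type. Boxer, Calegari, Emerton, Levin, Madapusi Pera and Patrikis~\cite{BCE} then constructed, over each CM field $F$, a strongly compatible system which has monodromy group $E_6$ at every prime and occurs in cohomology. Their system is shown to be automorphic only over an unspecified extension of $F$. It is ramified at several auxiliary primes, and its Hodge--Tate weights must be sufficiently general.

More recently, Kr\"amer, Litt and Maculan~\cite{KLM} found families of $E_6$-motives in the cohomology of surfaces. These have only three distinct Hodge--Tate weights, so they do not correspond to regular algebraic cusp forms. Motives with exceptional group and no ramification at all are predicted for $G_2$ and $F_4$ by the computations of Chenevier--Renard~\cite{CR} and Shan~\cite{Shan}. In this paper we construct $E_6$-systems which are automorphic over $F$ itself, we show that they exist in every regular weight, and we remove their ramification.

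Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $G\subset \GL_{27}$ be the simply connected group of type $E_6$ in a minuscule representation. By a \emph{cusp form over $F$} we always mean a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_{27}(\A_F)$. Attached to $\pi$ is a strongly compatible system of semisimple representations
\[
r_\lambda\colon G_F\to \GL_{27}(\overline{M}_\lambda),
\]
indexed by the finite places of a number field $M$. We normalize it to have weight zero, so that $r_\lambda^c\simeq r_\lambda^\vee$. At every finite place $w$, including those of the same residue characteristic as $\lambda$, the Frobenius-semisimple Weil--Deligne representation of $r_\lambda$ is pure and equal to $\rec(\pi_w)$; see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car12,Car14}. Let $H_\lambda$ be the Zariski closure of the image of $r_\lambda$. We write $H_\lambda=G$ when the two groups are conjugate.

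\begin{theorem}\label{thm:main}
Let $F$ be any imaginary CM field, and let $v_0$ be any finite place of $F^+$ which splits in $F$. There are infinitely many cusp forms $\pi$ over $F$ with the following properties.
\begin{itemize}
\item $H_\lambda=G$ for all $\lambda$.
\item $\pi$ is unramified at every finite place not above $v_0$, and has Iwahori-fixed vectors at the two places above $v_0$.
\item Each $r_\lambda$ is a subrepresentation of $H^i(X_{\overline F},\Qbar_l(j))$ for some smooth projective variety $X/F$ and some integers $i,j$.
\end{itemize}
\end{theorem}

For most $F$ the last ramified place can be removed as well.

\begin{theorem}\label{thm:levelone}
Suppose that $F$ has no subfield of discriminant $32009$. (For instance, $F$ may be any imaginary quadratic field, or any CM field unramified at the prime $32009$.) There are infinitely many cusp forms over $F$ which are unramified at every finite place and satisfy $H_\lambda=G$ for all but finitely many $\lambda$. For these $\lambda$, the representation $r_\lambda$ occurs in cohomology as in Theorem~\ref{thm:main}.
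\end{theorem}

Let $T\subset G$ be a maximal torus and let $\Lambda$ be the set of its $27$ weights. Call $\mu\in X_*(T)$ \emph{regular} if the integers $\langle \xi,\mu\rangle$, $\xi\in\Lambda$, are distinct.

\begin{theorem}\label{thm:weights}
Let $F$ be any imaginary CM field. Let $(\mu_\tau)_{\tau\colon F\to \C}$ be regular cocharacters with $\mu_{\tau c}=-\mu_\tau$. There are infinitely many cusp forms over $F$ which have $\tau$-Hodge--Tate weights $\{\langle\xi,\mu_\tau\rangle\}_{\xi\in\Lambda}$ for all $\tau$, and $H_\lambda=G$ for all $\lambda$.
\end{theorem}

The weights of a cusp form with some $H_\lambda\subset G$ are necessarily of this shape, so Theorem~\ref{thm:weights} covers every possible weight.

From \cite{BCE} we take the plan of starting with a mod $p$ representation valued in the normalizer of $T$ and lifting it by the method of Khare--Wintenberger~\cite{KW}, comparing with $\GL_{27}$ through \cite{BLGGT}. Our residual representations are induced along solvable towers, and so they are already automorphic over $F$. The deformation theory of Bellovin--Gee~\cite{BG} allows us to prescribe the local behaviour of the lifts freely.

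For Theorem~\ref{thm:levelone} we find a residual representation ramified only above $p$, and lift it to a crystalline representation. (Boxer, Calegari and Gee~\cite{BCG} use the same lifting method to produce level one forms of classical type.) There is then no unipotent ramification to force the monodromy to be large. Instead, the condition at $p$ prevents the component group from accounting for the induction.

For Theorem~\ref{thm:main} we remove auxiliary primes $q$ one at a time by moving along a $q$-adic eigenvariety for $U(27)$. This avoids any hypothesis on the reduction modulo $q$. Killing ramification in this way, with the help of the vanishing of adjoint Selmer groups, is an idea of Newton and Thorne~\cite{NT21}, building on work of Kisin and of Bella\"iche--Chenevier~\cite{BC}. They transfer a family from the smaller group $\GL_2$. We have no family on the smaller group to transfer. We show instead that, over the weights of $E_6$, the cubic form defining $G$ deforms along with the Galois representation.

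\begin{remark}{\bf What is not proved.}
One would like a single statement: level one, every CM field, and every $\lambda$. Theorem~\ref{thm:levelone} falls short of this in two ways. At finitely many $\lambda$ we cannot exclude that $H_\lambda$ has type $A_5+A_1$ or $3A_2$, although this would contradict the expected irreducibility of $r_\lambda$. Also, the construction uses one particular totally real field ramified at a single prime, and $F$ must be disjoint from it. Theorems~\ref{thm:main} and~\ref{thm:weights} have neither defect.
\end{remark}

\section{The mod $p$ representations}

Let $V=M_3\oplus M_3\oplus M_3$, with the matrix units as basis, and put
\[
f(A_0,A_1,A_2)=\det A_0+\det A_1+\det A_2-\mathrm{tr}(A_0A_1A_2).
\]
This is the norm form of the split Albert algebra. We take $G$ to be its stabilizer in $\GL(V)$ over $\Z[1/6]$; see \cite[Chapter 7]{SV}. The group $\SL_3^3$ acts by $A_i\mapsto g_iA_ig_{i+1}^{-1}$, and we take $T$ to be the image of its diagonal torus. Let $\Phi$ be the set of roots, normalized to have norm $(\alpha,\alpha)=2$. A difference of two distinct weights has norm $2$ or $4$, and the differences of norm $2$ are exactly the roots.

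Since $G$ is simply connected, centralizers of semisimple elements are connected \cite{Ste}. In particular, two commuting semisimple elements lie in a common maximal torus.

The group $G$ is stable under the inverse adjoint for the trace form of the Albert algebra. That form is obtained from the standard bilinear form on $V$ by applying the element $(A_0,A_1,A_2)\mapsto({}^tA_0,{}^tA_2,{}^tA_1)$ of $G$ to one variable. Hence $G$ is stable under $g\mapsto{}^tg^{-1}$. Let $\LG=G\rtimes\langle\jmath\rangle$, where $\jmath$ has order two and acts by this automorphism. This is a subgroup of the group $\mathcal{G}_{27}$ of \cite{CHT}. Every element of $T\jmath$ is an involution inverting $T$, so its fixed space in $\g=\Lie(G)$ has dimension $36$, the number of positive roots. For an $\LG$-valued representation $\rho$ or $\rhobar$ of $G_{F^+}$, we write $r$ or $\rbar$ for the action of $G_F$ on $V$.

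Let $u\in\SL_3$ be a cyclic permutation matrix. Define elements of $G$ by $x=(1,u,u^2)$, $z=(u,u,u)$ and
\[
y(A_0,A_1,A_2)=(A_1,A_2,A_0),\qquad s(A_0,A_1,A_2)=({}^tA_2,{}^tA_1,{}^tA_0).
\]
They are permutation matrices, so they commute with $\jmath$, and they normalize $T$. The group $P'=\langle x,y\rangle$ is the Heisenberg group of order $27$ and exponent $3$. It has centre $\langle z\rangle$ and acts simply transitively on $\Lambda$. The involution $s$ inverts $x$ and $y$ and centralizes $z$. Thus $P=P'\rtimes\langle s\rangle$ has derived group $P'$, it is generated by the conjugates of $s$, and the centralizer of $s$ in $P$ is $\langle s,z\rangle$. On $X_*(T)$ we have $z^2+z+1=0$, and $X_*(T)^s$ has rank two.

Let $m\geq5$ be prime. Over $\Fbar_m$, the $P'$-module $X^*(T)/m$ is the sum of the two eigenspaces of $z$, and each is irreducible of dimension three. The same holds for the dual module $T[m]$.

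\begin{lemma}\label{lem:distinct}
The $27$ weights are distinct on any non-zero $P'$-stable subgroup $A$ of $T[m]$.
\end{lemma}

\begin{proof}
The annihilator of $A$ in $X^*(T)/m$ is zero or an eigenspace of $z$, so it is isotropic. A difference of distinct weights has norm $2$ or $4$, which is non-zero modulo $m$.
\end{proof}

\begin{df}
Let $p>56$ and $m\geq5$ be distinct primes with $\zeta_p\notin F$. Let $L/F^+$ be a totally real Galois extension with group $P$ or $P'$. Put $E=LF$, and suppose that $\Gal(E(\zeta_p)/F(\zeta_p))\supset P'$. Let $G_{F^+}$ act on $T$ through
\[
\sigma\colon G_{F^+}\to\Gal(L/F^+)\times\Gal(F/F^+)\subset P\times\langle\jmath\rangle.
\]
A \emph{seed} is a homomorphism $\rho_0=\phi\sigma\colon G_{F^+}\to\LG(\Zbar_p)$, where $\phi$ is a cocycle with non-zero class in $H^1(G_{F^+},T[m])$. We write $\rhobar$ for its reduction.
\end{df}

A seed has finite image of order prime to $p$, and it sends complex conjugations into $T\jmath$. Since $[E:F^+]$ is prime to $m$, the group $A=\phi(G_E)$ is a non-zero $P'$-stable subgroup of $T[m]$.

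We will use the following construction twice. Let $\rho$ be a homomorphism from $G_K$ to the normalizer of $T$ in $\LG$. Let $K'/K$ be a finite Galois extension with $\rho(G_{K'})\subset T$, and let $\chi\colon G_{K'}\to T$ be a character. The corestriction $\cores(\chi)$ is a $T$-valued cocycle on $G_K$, so $\cores(\chi)\rho$ is a homomorphism. Its restriction to $G_{K'}$ is $\rho\cdot\prod_{\gamma\in\Gal(K'/K)}\gamma\chi$.

\begin{prop}\label{prop:aut}
For any seed, $\rbar|_{G_{F(\zeta_p)}}$ is irreducible, and $\rbar$ has a lift which comes from a cusp form over $F$ and is potentially diagonalizable above $p$.
\end{prop}

\begin{proof}
Complex conjugation acts by $-1$ on $A$ and trivially on $\Gal(E(\zeta_p)/E)$, so $\phi(G_{E(\zeta_p)})=A$. By Lemma~\ref{lem:distinct}, a $G_{F(\zeta_p)}$-stable subspace is a sum of weight lines. These are permuted transitively, which proves irreducibility.

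Fix a regular $\mu$, and extend each $\tau\colon F^+\to\Qbar_p$ to an embedding $\tilde\tau$ of the CM field $E$. Algebraic Hecke characters give a de Rham character $\chi\colon G_E\to T(\Zbar_p)$ with Hodge--Tate cocharacter $\mu$ at each $\tilde\tau$, $-\mu$ at each $\tilde\tau c$, and $0$ elsewhere. Replacing $\chi$ by a power and $\mu$ by a multiple, we may assume that $\chi$ is residually trivial.

Then $\rho=\cores(\chi)\rho_0$ lifts $\rhobar$ and has cocharacter $2\mu$ at $\tilde\tau$. So $r$ is regular and conjugate self-dual, and above $p$ it is potentially a sum of crystalline characters. Over the CM field $E^{P'}$, the representation $r$ is irreducible and induced from a character of $G_E$. The extension $E/E^{P'}$ is a tower of cyclic cubic extensions, so $r$ is automorphic over $E^{P'}$ by automorphic induction \cite{AC}. As $[E^{P'}:F]\leq2$, it is automorphic over $F$ by soluble descent \cite[Lemma 2.2.2]{BLGGT}.
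\end{proof}

To construct $L$ we need the basic step of the Scholz--Reichardt method; see \cite[\S2.1]{Ser08}.

\begin{lemma}\label{lem:central}
Let $\Pi$ be $P$ or $P'$, and let $\psi\colon G_\Q\to\Pi/\langle z\rangle$ be a surjection cutting out a totally real field. Suppose given lifts $\psi_l\colon G_{\Q_l}\to\Pi$ for all primes $l$, almost all unramified. Then $\psi$ has a lift to $\Pi$ which agrees with each $\psi_l$ on inertia. Every lift is surjective and cuts out a totally real field.
\end{lemma}

\begin{proof}
The obstruction lies in $H^2(G_\Q,\Z/3)$, which injects into the Brauer group of $\Q(\zeta_3)$. It vanishes locally, hence globally. A lift differs from $\psi_l$ by a character of $G_{\Q_l}$ with values in $\langle z\rangle$, and there is a Dirichlet character with the same restrictions to all inertia groups. Twist by its inverse. A lift is surjective because $\langle z\rangle$ is generated by the commutator of any lifts of the classes of $x$ and $y$. It kills complex conjugation because $z$ has odd order.
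\end{proof}

Let $\check\rho\in X_*(T)$ be half the sum of a system of positive coroots. For a place $v$ of $F^+$, write $G_v$ for a decomposition group.

\begin{prop}\label{prop:seed1}
Let $v_0$ be a finite place of $F^+$ split in $F$, of norm $q_0$. For arbitrarily large $p$ unramified in $F$, there are a seed $\rho_0$ and a finite set $\Sigma$ of rational primes, none below $v_0$, such that:
\begin{enumerate}
\item $\rho_0|_{G_F}$ is unramified outside $\Sigma$;
\item $\rhobar$ sends an arithmetic Frobenius at $v_0$ to $\check\rho(q_0)$;
\item every $q\in\Sigma$ splits completely in $F(\zeta_{3mp})$, and for $v\mid q$ the group $\rhobar(G_v)$ lies in a maximal torus of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m$ be a large prime. By Zsigmondy's theorem there is a prime $p$, necessarily greater than $m$, modulo which $q_0$ has order $m$. Let $\Omega$ be the Galois closure of $F(\zeta_{3mp})$ over $\Q$, and let $l_0$ be the prime below $v_0$. The field $\Omega$ is CM, so it contains no cube root of $l_0$. Choose distinct primes $q_1,q_2,q_3\neq l_0$ such that
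\begin{itemize}
\item $q_1$ splits completely in $\Omega(l_0^{1/3})$;
\item $q_2$ splits completely in $\Omega(l_0^{1/3},q_1^{1/3},\zeta_{q_1})$;
\item $q_3$ splits completely in $\Omega$ but not in $\Omega(l_0^{1/3})$.
\end{itemize}
Let $\chi_i$ be a cubic character of conductor $q_i$. The map $(\chi_1,\chi_2)\colon G_\Q\to P'/\langle z\rangle$ has cyclic decomposition groups and is trivial at $l_0$. Since $P'$ has exponent $3$, Lemma~\ref{lem:central} gives a lift to $P'$ unramified outside $q_1q_2$. As $\chi_3(l_0)\neq1$, a twist by a power of $\chi_3$ makes the lift trivial at $l_0$. Let $L_0$ be the field it cuts out. Every cubic subfield of $L_0$ ramifies at $q_1$ or $q_2$, so $L_0\cap\Omega=\Q$. Put $L=L_0F^+$.

Let $S_0$ consist of $v_0$, the places dividing $mpq_1q_2q_3\infty$, and the places ramified in $F/F^+$. Put $D=\Hom(T[m],\mu_m)$. The central element $z$ of $\Gal(\Omega L_0/F^+)$ has no non-zero fixed vector in $D$, so $H^1(\Gal(\Omega L_0/F^+),D)=0$. Thus each non-zero class in the finite group $H^1(G_{F^+,S_0},D)$ restricts to a non-zero homomorphism on $G_{\Omega L_0}$.

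By the \v{C}ebotarev theorem there is a finite set $R$ of places outside $S_0$ such that no such class is trivial at all places of $R$. We may take these places above primes other than $l_0$ which split completely in $\Omega L_0$. By Poitou--Tate duality, the map
\[
H^1(G_{F^+,S_0\cup R},T[m])\to\bigoplus_{v\in S_0}H^1(G_v,T[m])
\]
is surjective. Choose $\phi$ trivial on $S_0\smallsetminus\{v_0\}$ and equal at $v_0$ to the unramified character required by (2). This class is non-zero.

Let $\Sigma$ consist of $q_1,q_2,q_3$ and the primes below $R$. If $v\mid q\in\Sigma$, the image of inertia at $v$ is cyclic of order dividing $3m$, which divides $q-1$. So $\rhobar(G_v)$ is generated by two commuting semisimple elements of $G$.
\end{proof}

\begin{prop}\label{prop:seed2}
Suppose that $F$ has no subfield of discriminant $32009$. There are a seed with $\Gal(L/F^+)=P$ and a place $w_1\mid p$ of $F$ such that:
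\begin{enumerate}
\item $\rho_0|_{G_F}$ is unramified outside $p$;
\item if $w\mid p$ is ramified over $F^+$, then $\rho_0|_{G_{F_w}}$ is unramified;
\item one of the following holds:
\begin{enumerate}
\item[(a)] the inertia group of $w_1$ in $\Gal(E/F)$ is $\langle s\rangle$;
\item[(b)] $F_{w_1}=\Q_p$, the decomposition group of $w_1$ in $\Gal(E/F)$ is $\langle s\rangle$, and $\rhobar(G_{F_{w_1}})$ lies in a maximal torus of $G$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
The number $p_0=32009$ is prime. It is well known from tables of cubic fields to be the discriminant of more than one such field. Explicitly, the polynomials
\[
X^3-41X-95\qquad\text{and}\qquad X^3-X^2-20X-1
\]
are irreducible modulo $2$ and have discriminant $p_0$. Modulo $5$, the first splits and the second is irreducible. The compositum of their splitting fields is therefore totally real with group $(\Z/3)^2\rtimes\{\pm1\}=P/\langle z\rangle$. It is unramified outside $p_0$.

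The inertia group at $p_0$ has order two and is its own normalizer, so it is the whole decomposition group. Lemma~\ref{lem:central} now gives a totally real $P$-extension $L_0/\Q$, unramified outside $p_0$, with inertia group $\langle s\rangle$ at $p_0$. Every maximal subgroup of $P$ contains $z$. So the minimal subfields of $L_0$ other than $\Q$ are quadratic or cubic, of discriminant $p_0$. Hence $L_0\cap F=\Q$. Put $L=L_0F^+$. The condition $\Gal(E(\zeta_p)/F(\zeta_p))\supset P'$ holds for every $p$, because $P'=[P,P]$. By Abhyankar's lemma, $E/F$ is ramified exactly at the places above $p_0$ of odd absolute ramification index.

We next choose $p$, $m$ and $w_1$ so that, if $v_1$ is the place of $F^+$ below $w_1$,
\begin{equation}\label{eq:h0}
\Hom_{G_{v_1}}(T[m],\mu_m)\neq0.
\end{equation}

Suppose first that $E/F$ is ramified at some place $w_1$. Take $p=p_0$. Then $\zeta_p\notin F$, since $\sqrt{p}\notin F$. The place $v_1$ is unramified in $F$, so its inertia group acts on $T$ through $\langle s\rangle$, and a Frobenius acts through $\langle s,z,\jmath\rangle$. On the rank one $\Z[z]$-module $X_*(T)^s$, this Frobenius is a root of unity of some order $e\mid6$. Let $p^d$ be the norm of $v_1$. Then \eqref{eq:h0} holds as soon as $p$ has order $de$ modulo $m$. If $de\geq3$, Zsigmondy's theorem supplies such an $m$, and $m\geq5$ because $m\equiv1 \pmod{de}$. If $de=2$ take $m=5$, and if $de=1$ take $m=4001$.

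Suppose instead that $E/F$ is everywhere unramified. Choose a prime $m\geq5$ unramified in $E$. Choose a degree one place $v_1$, above a prime $p>56$ unramified in $E$, whose Frobenius in $\Gal(E(\zeta_m)/F^+)$ is $s$ on $L$ and trivial on $F(\zeta_m)$. Then \eqref{eq:h0} holds. Also $p\equiv1\pmod m$, so any seed has abelian image at $v_1$, generated by two semisimple elements. This gives (b).

In either case, consider the classes in $H^1(G_{F^+},T[m])$ which are unramified at every finite place other than $v_1$. We bound their number by the Greenberg--Wiles formula. The global $H^0$ terms vanish, since neither $T[m]$ nor its dual has a $P'$-stable line. The unramified conditions contribute $1$. The real places contribute $1$, since complex conjugation acts by $-1$. The place $v_1$ contributes the order of the group in \eqref{eq:h0}. So there is a non-zero class $\phi$ of this kind, and it defines a seed.

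Property (1) is clear. In (2), the place $w$ is not above $v_1$ and $E/F$ is unramified at $w$, so $\rho_0|_{G_{F_w}}$ is unramified.
\end{proof}

\section{Lifting Galois representations}

Fix a seed $\rho_0$. We begin with local lifts above $p$. For $v\mid p$, choose a place $w\mid v$ of $F$, and extend each $\tau\colon F^+_v\to\Qbar_p$ to an embedding $\tilde\tau$ of an algebraic closure of $F_w$. A de Rham lift of $\rhobar|_{G_v}$ has a Hodge--Tate cocharacter at each $\tilde\tau$, well defined up to $G$-conjugacy.

\begin{lemma}\label{lem:local}
Suppose that $F_w/F^+_v$ is unramified or that $\rho_0|_{G_{F_w}}$ is unramified. For every tuple $(\mu_\tau)$ in $X_*(T)$, there is a lift of $\rhobar|_{G_v}$ to $\LG(\Zbar_p)$ which has cocharacter $\mu_\tau$ at $\tilde\tau$ and is potentially a sum of crystalline characters. For all tuples in some coset of a subgroup of finite index, the lift can be taken to be crystalline over $F_w$. If $\rhobar(G_v)$ lies in a torus of $G$, the lifts can also be taken to have values in a torus.
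\end{lemma}

\begin{proof}
Write $K=F_v^+$, and let $\mathcal N$ be the normalizer of $T$ in $\LG$. We first find, up to conjugation, a lift of the form $\cores(\chi)\rho_1$. Here $\rho_1\colon G_K\to\mathcal N(\Zbar_p)$ is to be unramified over $F_w$, the extension $K'/F_w$ finite and unramified with $\rho_1(G_{K'})\subset T$, and $\chi\colon G_{K'}\to T(\Zbar_p)$ crystalline. If $\rho_0|_{G_{F_w}}$ is unramified, take $\rho_1=\rho_0$ and $\chi=1$.

Suppose that $F_w/K$ is unramified. Then $\rhobar(I_K)$ is generated by a semisimple element $a\in G(\Fbar_p)$. A Frobenius acts on the connected reductive group $Z_G(a)$ by an automorphism of order prime to $p$. It therefore preserves a maximal torus \cite[Theorem 7.5]{Ste}, and this torus contains $a$. After conjugation, $\rhobar(G_K)\subset\mathcal N$ and $\rhobar(I_K)\subset T$.

Choose $K'/K$ unramified with $\rhobar(G_{K'})\subset T$. Let $C$ be its Galois group and $k'$ its residue field. By class field theory, $\rhobar|_{I_K}$ is a $C$-invariant element of $\Hom(k'^\times,T(\Fbar_p))$. The module $k'^\times$ is the cokernel of an injective endomorphism of $\Z[C]$, and $T(\Fbar_p)$ is divisible. Hence $\Hom(k'^\times,T(\Fbar_p))$ is the kernel of a surjection of coinduced modules, and is cohomologically trivial. So $\rhobar|_{I_K}$ is a norm: there is a character $\overline\chi\colon G_{K'}\to T(\Fbar_p)$ such that $\cores(\overline\chi)^{-1}\rhobar$ is unramified. Let $\rho_1$ be an unramified $\mathcal N$-valued lift of this homomorphism, and let $\chi$ be a crystalline lift of $\overline\chi$. If $\rhobar(G_K)$ lies in a torus of $G$, we use this construction with $K'=K$.

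Now let $(\nu_\tau)$ be any tuple in $X_*(T)$. Lubin--Tate characters give a crystalline character $G_{K'}\to T(\Zbar_p)$ with cocharacter $\nu_\tau$ at $\tilde\tau$ and $0$ at the other embeddings. Divide it by the Teichm\"uller lift of its reduction, and call the result $\chi'$. This character is residually trivial and potentially crystalline. It is crystalline if the $\nu_\tau$ are sufficiently divisible. Replacing $\chi$ by $\chi\chi'$ adds $\nu_\tau$ to the cocharacter at $\tilde\tau$. Since $K'/F_w$ is unramified, the lift is crystalline over $F_w$ whenever $\chi'$ is crystalline.
\end{proof}

In the situation of Proposition~\ref{prop:seed1}, we define the \emph{Steinberg lift} of $\rhobar|_{G_{v_0}}$ as follows. Frobenius maps to $\check\rho(q_0)$, and a generator of tame inertia maps to $\exp(pN_0)$, where $N_0$ is a sum of simple root vectors. The Jordan blocks of $N_0$ on $V$ have sizes $17$, $9$ and $1$. Say that a cusp form is \emph{principal} at $w$ if the Weil group representation in $\rec(\pi_w)$ is unramified and the monodromy operator satisfies $N^{16}\neq0$. In that case $\pi_w$ has Iwahori-fixed vectors.

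\begin{theorem}\label{thm:lift}
Let $S$ be a finite set of finite places of $F^+$ containing those above $p$ and those where $\rho_0$ ramifies. For $v\in S$, let $\rho_v$ be a lift of $\rhobar|_{G_v}$ to $\LG(\Zbar_p)$. For $v\mid p$, assume that $\rho_v$ is potentially a sum of crystalline characters and has regular cocharacters. Then $\rhobar$ has a lift $\rho\colon G_{F^+}\to\LG(\Zbar_p)$, unramified outside $S$, such that $r$ comes from a cusp form $\pi$ over $F$ and the following hold for $w\mid v\in S$.
\begin{enumerate}
\item If $v\mid p$, then $\rho|_{G_v}$ has the same cocharacters as $\rho_v$, and is crystalline over $F_w$ if $\rho_v$ is. If $F_w=\Q_p$ and $\rho_v$ is a sum of crystalline characters, then $r|_{G_{F_w}}$ is triangularizable.
\item If $v\nmid p$ and $\rho_v$ has finite image, then $r$ and $\rho_v$ are isomorphic as representations of $I_{F_w}$ on $V$.
\item If $\rho_v$ is the Steinberg lift, then $\pi$ is principal at $w$.
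\end{enumerate}
\end{theorem}

\begin{proof}
Work over the ring of integers $\cO$ of a sufficiently large finite extension of $\Q_p$. For $v\in S$, choose a geometrically irreducible component $C_v$ through $\rho_v$ of the generic fibre of the $\LG$-valued lifting ring. For $v\mid p$ we use the potentially crystalline lifting ring with the Hodge and inertial types of $\rho_v$ \cite[\S3.3]{BG}. Let $R$ be the universal ring for deformations of $\rhobar$ which are unramified outside $S$ and, at each $v\in S$, factor through the reduced $\cO$-flat quotient defined by $C_v$.

The representation $\rhobar$ is odd and the Hodge types are regular. By Proposition~\ref{prop:aut} and Schur's lemma, $G_{F(\zeta_p)}$ has no invariants in the semisimple module $\g\subset\mathfrak{sl}_{27}$, or in its dual. These are the hypotheses of \cite[Proposition 4.2.6]{BG}, which gives $\dim R\geq1$.

We show that $R$ is finite over $\cO$. Choose a totally real quadratic extension $F_1^+/F^+$ such that $F_1=FF_1^+$ is linearly disjoint over $F$ from the field cut out by $\rbar$ and $\zeta_p$, and all places above $S$ split in $F_1/F_1^+$. Let $u$ be a place of $F_1$ above $v\in S$, one from each conjugate pair. Restriction maps $C_v$ into some irreducible component $C_u$ of the $\GL_{27}$-valued lifting space at $u$, again potentially crystalline if $u\mid p$. Choose a point of $C_u$ which lies on no other component. If $u\mid p$ the components are disjoint, and we take the restriction of $\rho_v$, which is potentially diagonalizable.

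We have $p>2(27+1)$ and $\zeta_p\notin F_1$. By Proposition~\ref{prop:aut} and base change, $\rbar|_{G_{F_1}}$ is potentially diagonalizably automorphic, and it is irreducible over $F_1(\zeta_p)$. So \cite[Theorem 4.4.1]{BLGGT} gives an automorphic lift over $F_1$, unramified outside $S$, which lies on every $C_u$. By \cite[Theorem 2.3.2]{BLGGT}, the polarized deformation ring $R_1$ over $F_1$ defined by the $C_u$ is finite over $\cO$.

The natural map $R_1\to R$ is finite. Indeed, restriction to $F_1^+$ induces a finite map of unrestricted $\mathcal G_{27}$-valued deformation rings \cite[Lemma 1.2.3]{BLGGT}. Moreover, the unrestricted $\mathcal G_{27}$-valued ring over $F^+$ surjects onto $R$, because $\g$ is a direct summand of the Galois module $\gl_{27}$.

Thus $R$ is finite over $\cO$ and has positive dimension, so it has a $\Zbar_p$-point $\rho$. The representation $r$ is regular, polarized and potentially diagonalizable. It is automorphic over $F$ by Proposition~\ref{prop:aut} and \cite[Theorem 4.2.1]{BLGGT}.

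The first sentence of (1) follows from the choice of $C_v$. For the second, $\rho_v$ is ordinary, and the ordinary locus in a crystalline lifting space is a union of irreducible components \cite[Lemma 3.10]{Ger}.

In (2), let $I'$ be the kernel of $\rho_v$ on inertia. Since $\rho_v$ has finite image, $\Hom_{G_v}(I',\g)=\Hom_{G_v}(\Z_p(1),\g)=0$, with coefficients in $\Qbar_p$. By induction on length, $I'$ acts trivially in every infinitesimal deformation of $\rho_v$, and hence on all of $C_v$. The character of the resulting representation of the finite group $I_v/I'$ is constant on $C_v$.

In (3), the eigenvalues of Frobenius on $\ker(\mathrm{ad}\,N_0)\subset\g$ are positive powers of $q_0$. So $H^0(G_v,\g)=H^0(G_v,\g(1))=0$, and therefore $H^1(G_v,\g)=0$. All infinitesimal deformations of $\rho_v$ are thus conjugate to it, and all characteristic polynomials are constant on $C_v$. Hence $r(I_{F_w})$ is unipotent and Frobenius has the eigenvalues $q_0^{\pm8}$. Purity of weight zero forces $N^{16}\neq0$.
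\end{proof}

\section{Controlling the image}

\subsection{Subgroups}
In the next two lemmas the base field is algebraically closed of characteristic zero.

\begin{lemma}\label{lem:rank6}
Let $H\subset\GL_{27}$ be a connected reductive group with maximal torus $T$.
\begin{enumerate}
\item If $H$ is semisimple and not conjugate to $G$, then it has type $A_5+A_1$ or $3A_2$. The constituents of $V$ then have dimensions $12,15$ or $9,9,9$ respectively.
\item If $H$ is irreducible, it is conjugate to $G$.
\item If $\Lie(H)$ contains a nilpotent $N$ with $N^{16}\neq0$, then $H$ is conjugate to $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta$ be a root of $H$. The reflection $s_\beta$ preserves $\Lambda$. It therefore preserves the form $\sum_{\xi\in\Lambda}\xi\otimes\xi$, which is proportional to the Killing form of $G$, and so it preserves $\Phi$. Now $\mathrm{Aut}(\Phi)=W(G)\times\{\pm1\}$ and $-\Lambda\neq\Lambda$. So $s_\beta$ is a reflection in $W(G)$, and $\beta$ is a rational multiple of an element of $\Phi$. Being a difference of weights, $\beta$ has norm $2$ or $4$, so $\beta\in\Phi$.

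Thus the root system $\Phi_H$ is a subsystem of $\Phi$. The weights are minuscule for $H$, so the constituents of $V$ correspond to the orbits of $W(H)$ on $\Lambda$. If $\Phi_H=\Phi$, then $H$ is conjugate to $G$. The proper subsystems of rank six are $A_5+A_1$ and $3A_2$, which gives (1). An irreducible $H$ is semisimple, since $T\subset\SL_{27}$. This gives (2).

For (3), complete $N$ to an $\mathfrak{sl}_2$-triple, and conjugate so that its semisimple element $h$ is dominant in $\Lie(T)$ for $H$. Then $\langle\alpha,h\rangle\leq2$ for the simple roots $\alpha$ of $H$. For some $H$-dominant $\xi\in\Lambda$ we get
\[
16\leq\langle\xi,h\rangle\leq\sum_{\alpha\in\Phi_H^+}\langle\xi,\alpha^\vee\rangle=\#\{\alpha\in\Phi_H:(\xi,\alpha)=1\}.
\]
There are exactly $16$ roots $\alpha\in\Phi$ with $(\xi,\alpha)=1$, so all of them lie in $\Phi_H$. They form a half-spin representation of the subsystem $D_5$ orthogonal to $\xi$, and each root of $D_5$ is obtained by reflecting one of them in another. Hence $\Phi_H=\Phi$.
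\end{proof}

\begin{lemma}\label{lem:dynkin}
Let $H\subset G$ be a reductive subgroup containing a conjugate of a regular cocharacter. If $\Lie(H)$ contains a nilpotent $N$ with $N^{16}\neq0$, then $H=G$.
\end{lemma}

\begin{proof}
Apply the inequality above to $G$. The highest weight is a strictly positive combination of simple roots, so $\langle\alpha,h\rangle=2$ for all of them, and $N$ is regular nilpotent in $\g$. By Dynkin's classification (see \cite{SS}), $\Lie(H)$ is a principal $\mathfrak{sl}_2$, $\mathfrak f_4$ or $\g$. For the first two, the zero weight has multiplicity three in $V$, so there is no regular cocharacter.
\end{proof}

\subsection{Changing the prime}
We use Serre's theorem that, in a semisimple compatible system, the component group of the monodromy group and the conjugacy class of its maximal torus do not depend on $\lambda$; see \cite[Propositions 6.12 and 6.14]{LP}.

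\begin{prop}\label{prop:lambda}
Let $\pi$ be a cusp form over $F$ with $H_{\lambda_0}=G$ for one place $\lambda_0$.
\begin{enumerate}
\item If $\pi$ is principal at some place $w$, then $H_\lambda=G$ for all $\lambda$.
\item In any case, $H_\lambda=G$ for all but finitely many $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Every $H_\lambda$ is connected and, after conjugation, has maximal torus $T$. The Weil--Deligne representation at $w$ defines a fibre functor on the representations of $H_\lambda$, even when $w$ and $\lambda$ have the same residue characteristic. Over $\overline M_\lambda$ this functor is isomorphic to the forgetful one. So $\Lie(H_\lambda)$ contains a conjugate of the monodromy operator, and (1) follows from Lemma~\ref{lem:rank6}(3).

For (2), we first make an observation. \emph{If $t$ is a representation of $H_\lambda$ of dimension less than $27$, and $t\circ r_\lambda$ belongs to a compatible system, then $t$ is trivial.} Indeed, the direct sum of the two systems has connected monodromy of rank six at $\lambda$, and hence everywhere. At a place above $\lambda_0$ this group surjects onto the simply connected group $G$, so it is $G$. The second system is therefore trivial there, and so it is trivial at $\lambda$.

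De Rham characters belong to compatible systems, so every $H_\lambda$ is semisimple. Suppose that $H_\lambda\neq G$. Then $H_\lambda$ is as in Lemma~\ref{lem:rank6}(1). The involution $t\mapsto(t^c)^\vee$ permutes the constituents of $r_\lambda$ and preserves dimensions, so it fixes one constituent $t$. The constituents are pairwise non-isomorphic. The pairing on $r_\lambda$, which is symmetric because $27$ is odd, therefore restricts to a perfect symmetric pairing on $t$. Thus $t$ is regular, polarized and totally odd.

Let $l$ be the prime below $\lambda$, and assume that it is large. Then $t$ is Fontaine--Laffaille above $l$, hence potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}. Hui \cite[Theorem 1.2 and \S4.1]{Hui} has proved that, for all but finitely many $\lambda$, every irreducible subrepresentation of $r_\lambda$ with monodromy of type $A$ is residually irreducible. So $\overline t$ is irreducible.

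It remains irreducible over $F(\zeta_l)$. Otherwise $\overline t\simeq\overline t\otimes\psi$ for a character $\psi$ of order at most $15$ which is ramified above $l$. On inertia, $\psi$ is a ratio of two characters occurring in $\overline t$. It is therefore a product of fundamental characters with exponents bounded independently of $l$. For large $l$, such a product is trivial or has order greater than $15$.

These are the hypotheses of \cite[Theorem 5.5.1]{BLGGT}, which places $t$ in a compatible system. This contradicts the observation.
\end{proof}

\subsection{Level one}

\begin{proof}[Proof of Theorem~\ref{thm:levelone}]
There are finitely many conjugacy classes of connected semisimple subgroups of $G$. So, outside a finite union of hyperplanes, a cocharacter of $T$ is regular and is not conjugate into a semisimple subgroup of rank less than six.

Take the seed of Proposition~\ref{prop:seed2}. Above $p$, Lemma~\ref{lem:local} provides lifts which are crystalline over $F_w$ and whose cocharacters avoid these hyperplanes. There are infinitely many choices of cocharacters. In case (b), take the lift at $w_1$ to have values in a torus. At the other places where $\rho_0$ ramifies, take $\rho_v=\rho_0|_{G_v}$. Theorem~\ref{thm:lift} gives a cusp form $\pi$ for which $r$ is crystalline above $p$ and unramified elsewhere. So $\pi$ is everywhere unramified.

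Let $H\subset G$ be the monodromy group of $r$, and let $T_H$ be a maximal torus of $H^\circ$. The Hodge--Tate cocharacters factor through $H^\circ$, so $T_H$ has $27$ distinct weights. The group $H_1=H^\circ Z_H(T_H)$ is normal of finite index in $H$. It has the same invariant subspaces as $H^\circ$, since these are sums of weight lines. Let $F'/F$ be the extension cut out by $H/H_1$.

In case (a), $F'/F$ is unramified at $w_1$, because a crystalline representation with finite image is unramified. In case (b), we claim that $w_1$ splits completely in $F'$. The Zariski closure $J$ of $r(G_{F_{w_1}})$ is triangularizable, and a maximal torus $T_J$ of $J$ has $27$ distinct weights. By conjugacy of maximal tori, $J=J^\circ N_J(T_J)$. Commutators in $J$ are unipotent, so $N_J(T_J)$ centralizes $T_J$. Taking $T_H\supset T_J$, we have $Z_H(T_J)=Z_H(T_H)$. Hence $J\subset H_1$, as claimed.

In both cases, $\rbar(G_{F'})$ is a normal subgroup of $\rbar(G_F)$ containing an element above $s$. So it surjects onto $P$, and it contains $[z,A]=A$. It is therefore all of $\rbar(G_F)$. Thus $H_1$ is irreducible, and so is $H^\circ$. In particular $H^\circ$ is semisimple. By the choice of cocharacters it has rank six, so $H=G$ by Lemma~\ref{lem:rank6}(2). Now apply Proposition~\ref{prop:lambda}(2). The assertion about cohomology is treated in \S\ref{sec:comp}.
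\end{proof}

\subsection{Arbitrary weights}
Call $a\in\GL_{27}$ \emph{very regular} if it has distinct eigenvalues and its fixed space in $\Sym^3V$ has the same dimension as $(\Sym^3V)^T$. For $a\in T$, this says that $\beta(a)\neq1$ for every $\beta$ in the finite set
\[
\mathcal B=\bigl((\Lambda-\Lambda)\cup(\Lambda+\Lambda+\Lambda)\bigr)\smallsetminus\{0\}.
\]
Say that $\pi$ is \emph{very regular at $q$} if $q$ splits completely in $F$ and, for all $w\mid q$, the parameter $\rec(\pi_w)$ is a sum of tamely ramified characters on which a generator of tame inertia acts by a very regular element.

\begin{prop}\label{prop:start}
Let $v_0$ be a finite place of $F^+$ split in $F$. There are a prime $p$, a finite set of primes $\Sigma$, none below $v_0$, and a cusp form $\pi$ with $H_\lambda=G$ for all $\lambda$, such that $\pi$ is principal above $v_0$, very regular at each $q\in\Sigma$, and unramified away from $v_0$, $\Sigma$ and $p$. We may require in addition either that $\pi$ is unramified above $p$, or that it has any prescribed weights as in Theorem~\ref{thm:weights}.
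\end{prop}

\begin{proof}
Fix $\nu\in X_*(T)$ with $\langle\beta,\nu\rangle\neq0$ for all $\beta\in\mathcal B$. Take the seed of Proposition~\ref{prop:seed1}, with $p$ so large that it divides none of these integers. At $v_0$ use the Steinberg lift. Above $p$ use Lemma~\ref{lem:local}, either with the prescribed cocharacters or with regular ones for which the lift is crystalline. At places ramified in $F/F^+$ use $\rho_0$.

Let $v\mid q\in\Sigma$. After conjugation, $\rhobar|_{G_v}$ has values in $T$. Since $q\equiv1\pmod p$, there is a ramified character $\eta$ of $G_v$ of order $p$. Let $\rho_v$ be the product of $\nu\circ\eta$ and the Teichm\"uller lift of $\rhobar|_{G_v}$. A generator of tame inertia maps to an element $a$ of order dividing $q-1$. The order of $\beta(a)$ is divisible by $p$ for every $\beta\in\mathcal B$, so $a$ is very regular.

Apply Theorem~\ref{thm:lift}. Above $\Sigma$, Frobenius commutes with the image of inertia, so $\pi$ is very regular there. The monodromy group of $r$ is $G$ by Lemma~\ref{lem:dynkin}, and Proposition~\ref{prop:lambda}(1) deals with the other $\lambda$.
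\end{proof}

This proves Theorem~\ref{thm:weights}: the form $\pi$ is ramified above $v_0$, so varying $v_0$ gives infinitely many forms.

\section{Removing ramification}

\begin{theorem}\label{thm:kill}
Let $\pi$ be a cusp form with $H_\lambda=G$ for all $\lambda$, ramified only at places split over $F^+$. Suppose that $\pi$ is principal above $v_0$, and very regular at a prime $q$ not below $v_0$. Then there are infinitely many cusp forms $\pi'$ with $H_\lambda=G$ for all $\lambda$ such that:
\begin{enumerate}
\item $\pi'$ is unramified above $q$, and at every place where $\pi$ is unramified;
\item $\pi'$ is principal above $v_0$;
\item $\pi'$ is very regular at every prime $q'\neq q$ at which $\pi$ is very regular.
\end{enumerate}
\end{theorem}

Start from the form of Proposition~\ref{prop:start} which is unramified above $p$, and apply this theorem to each $q\in\Sigma$ in turn. This proves the first two assertions of Theorem~\ref{thm:main}. The rest of this section is the proof of Theorem~\ref{thm:kill}.

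Let $r\colon G_F\to G(K)$ be a $q$-adic member of the compatible system of $\pi$, where $K/\Q_q$ is finite and is enlarged when necessary. There is a matrix $a$ with $r(cgc)=a\,{}^tr(g)^{-1}a^{-1}$. It normalizes $G$, so after scaling it lies in $G$. The element $(a\jmath)^2=\pm1$ lies in $G$, so it is $1$. Hence $c\mapsto a\jmath$ extends $r$ to a homomorphism $\rho\colon G_{F^+}\to\LG(K)$.

We use $(\varphi,\Gamma)$-modules over the Robba ring $\cR$, as in \cite[Chapter 2]{BC}. The cyclotomic character has weight $-1$. We need two facts about these modules.
\begin{enumerate}
\item[(D1)] $H^0(\cR(\delta))=0$ unless $\delta(u)=u^{-i}$ for some integer $i\geq0$.
\item[(D2)] An extension of de Rham modules is de Rham if every weight of the submodule is less than every weight of the quotient. (See the proof of \cite[Proposition 2.3.4]{BC}.)
\end{enumerate}

\subsection{A triangulation adapted to $G$}
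Choose a place $w$ of $F$ above each $v\mid q$. By the Tannakian formalism, we may identify the Weil--Deligne representation of $r|_{G_{F_w}}$ with $V$ in such a way that the Weil group acts through $G$ and the Hodge filtration is split by a cocharacter of $G$. Inertia has distinct eigenvalues, so we may assume that the Weil group acts by a tame character $\chi_v\colon\Q_q^\times\to T(K)$.

The stabilizer in $G$ of the Hodge filtration is a Borel subgroup $B'$. The Weyl translates of the big cell cover the flag variety, so there is a Borel subgroup $B\supset T$ opposite to $B'$. Write $B\cap B'=bTb^{-1}$ with $b\in B$. Then the Hodge filtration is split by $b\mu_vb^{-1}$ for a regular $\mu_v\in X_*(T)$.

Number the weights $\xi_{v,1},\dots,\xi_{v,27}$ so that the integers $\langle\xi_{v,i},\mu_v\rangle$ increase. For every $i$, the span of the first $i$ weight lines is stable under $B$. This flag is therefore stable under the Weil group and opposite to the Hodge filtration. In other words, it is a non-critical refinement. It corresponds to a triangulation of $D_{\mathrm{rig}}(r|_{G_{F_w}})$ with graded pieces $\cR(\delta_{v,i})$, where
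\[
\delta_{v,i}=\xi_{v,i}\circ\delta_v,\qquad \delta_v(u)=\chi_v(u)\mu_v(u)^{-1}.
\]
Since $\pi$ is very regular at $q$, fact (D1) gives
\begin{equation}\label{eq:vanish}
H^0(\cR(\beta\circ\delta_v))=0\qquad\text{for all }\beta\in\pm\mathcal B.
\end{equation}
In particular the triangulation is strict. Moreover, a deformation of $r|_{G_{F_w}}$ carries at most one triangulation lifting it, and the existence of one is a closed condition \cite[Propositions 2.3.6 and 2.3.9]{BC}.

\subsection{The eigenvariety}
Choose a totally real quadratic extension $F_1^+/F^+$ in which $q$ splits completely, such that $F_1=FF_1^+$ is unramified over $F_1^+$ at all finite places. Above $q$ we use the places of $F_1$ which divide the chosen places $w$. The base change of $\pi$ to $F_1$ is cuspidal, and it descends to a definite unitary group. Choose a tame level which is hyperspecial wherever $\pi$ is unramified.

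Let $\cE$ be the eigenvariety of this tame level, with its Galois representations twisted to match our normalization. It is a reduced closed subspace of $\mathcal X\times\mathcal T$. Here $\mathcal X$ parametrizes conjugate self-dual pseudocharacters of $G_{F_1}$ which are unramified wherever $\pi$ is. The space $\mathcal T$ parametrizes $27$-tuples $(\delta_i)$ of characters of $\Q_q^\times$, one tuple for each place of $F_1^+$ above $q$. Restriction to $\Z_q^\times$ gives the weight map $\kappa$ to a smooth space $\cW$. We use the following standard properties; see \cite[\S2]{NT21} and \cite[Chapter 7]{BC}.
\begin{enumerate}
\item[(E1)] $\cE$ is equidimensional of dimension $\dim\cW$, and it contains the classical point $x_0=(\mathrm{tr}\,r|_{G_{F_1}},(\delta_{v,i}))$.
\item[(E2)] Suppose that a point of $\cE$ has weight $(u^{-h_i})$ at each place, with $h_i\in\Z$, and that the differences $h_{i+1}-h_i$ are large in terms of the valuations of the $\delta_i(q)$. Then the point is classical, and its Galois representation is de Rham and trianguline with parameter $(\delta_i)$. Such points are Zariski dense in a basis of neighbourhoods of $x_0$.
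\end{enumerate}

The group $r(G_{F_1(\zeta_{q^\infty})})$ is Zariski dense in $G$, and so it is irreducible. Under this hypothesis the adjoint Bloch--Kato Selmer group of a polarizable regular algebraic cusp form vanishes, by Newton--Thorne \cite{NT23} and Thorne \cite{Tho}. The local components are generic, so $H^1_f=H^1_g$ at every place (see \cite[\S1.2]{All}). Hence:
\begin{enumerate}
\item[(E3)] A class in $H^1(G_{F_1^+},\gl_{27})$ which is unramified almost everywhere and de Rham above $q$ is zero.
\end{enumerate}

The non-trivial element $\gamma$ of $\Gal(F_1/F)$ acts on $\mathcal X\times\mathcal T$ and on $\cW$, and it fixes $x_0$. Let $Y=\cE\cup\gamma\cE$ with its reduced structure. Since $r|_{G_{F_1}}$ is irreducible, the universal pseudocharacter comes from a deformation
\[
G_{F_1^+}\to\GL_{27}(\widehat\cO_{Y,x_0})\rtimes\langle\jmath\rangle
\]
of $\rho|_{G_{F_1^+}}$. The next lemma follows the argument of \cite[\S2]{NT21}.

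\begin{lemma}\label{lem:etale}
Over each Artinian quotient of $\widehat\cO_{Y,x_0}$, this deformation has triangulations above $q$ lifting the given ones, with parameters given by the map $Y\to\mathcal T$. The map $\kappa\colon Y\to\cW$ is \'etale at $x_0$.
\end{lemma}

\begin{proof}
Replace $Y$ by a small affinoid neighbourhood of $x_0$ which carries a family of representations. By (E2) and (D1), this family is strictly trianguline with the given parameters at a Zariski dense set of points. By \eqref{eq:vanish} we may include $x_0$ in this set. By \cite[Corollary 6.3.10]{KPX}, there is a proper birational map $Y'\to Y$ such that the family is triangulated, with these parameters, near every point $x'$ above $x_0$. Since $Y$ is reduced, the map $\widehat\cO_{Y,x_0}\to\prod_{x'}\widehat\cO_{Y',x'}$ is injective. The first assertion follows, because it is a closed condition on deformations.

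A tangent vector killed by $d\kappa$ gives a trianguline first-order deformation whose parameters are constant on $\Z_q^\times$. This deformation is de Rham by (D2), and so it is trivial by (E3). By uniqueness of the triangulation its parameters are constant, so the tangent vector is zero. Hence $\widehat\cO_{\cW,\kappa(x_0)}\to\widehat\cO_{Y,x_0}$ is surjective. The source is a domain of the same dimension as the target, so the map is an isomorphism.
\end{proof}

In particular $Y=\cE$ near $x_0$. Let
\[
\cW_G=\prod_{v\mid q}\Hom(\Z_q^\times,T),
\]
where $v$ runs over places of $F^+$. Embed it in $\cW$ by using the weights $\xi_{v,i}$ at both places of $F_1^+$ above $v$. It contains $\kappa(x_0)$ and is fixed pointwise by $\gamma$.

Let $U$ be a small connected affinoid neighbourhood of $x_0$ in $\kappa^{-1}(\cW_G)$. By Lemma~\ref{lem:etale}, we may assume that $U\subset\cE$, that $\kappa$ identifies $U$ with an open subspace of $\cW_G$, and that $\gamma$ fixes $U$ pointwise. We may also assume that $U$ carries a representation $r_U\colon G_{F_1}\to\GL_{27}(\cO(U))$ which is irreducible at every point.

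Let $\tilde\gamma\in G_F$ lift $\gamma$. After shrinking $U$, there is a matrix $M_\gamma$ which intertwines $r_U$ with its conjugate by $\tilde\gamma$ and has value $r(\tilde\gamma)$ at $x_0$. The scalar $M_\gamma^2r_U(\tilde\gamma^2)^{-1}$ equals $1$ at $x_0$, so it has a square root near $x_0$. Rescaling $M_\gamma$, we extend $r_U$ to a representation of $G_F$ which specializes to $r$.

\subsection{The cubic form deforms}
Let $W=\Sym^3V^\vee$, and let $O\subset W$ be the orbit of $f$ under $\GL_{27}$. It is a smooth locally closed subvariety, stable under scalars. Through the identification $O=(\GL_{27}\rtimes\langle\jmath\rangle)/\LG$, it also carries an action of $\jmath$. Its tangent space $\gl_{27}/\g$ at $f$ is a direct summand of the $\LG$-module $\gl_{27}$, and also of the $G$-module $W$.

\begin{prop}\label{prop:cubic}
After shrinking $U$, the representation $r_U$ of $G_F$ takes values in a conjugate of $G$ at every point of $U$.
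\end{prop}

\begin{proof}
Let $\mathfrak m\subset\cO(U)$ be the ideal of $x_0$. Put $R=\cO(U)/\mathfrak m^{n+1}$ and $I=\mathfrak m^nR$, where $n\geq1$. Suppose that $f$ has been lifted to a $G_{F_1^+}$-fixed point $f_n\in O(R/I)$. Its lifts to $O(R)$ form a torsor under $(\gl_{27}/\g)\otimes I$. So the obstruction to finding a fixed lift is a class
\[
o\in H^1(G_{F_1^+},\gl_{27}/\g)\otimes I,
\]
which is unramified almost everywhere. By (E3), it vanishes if it is de Rham above $q$.

Fix a place of $F_1^+$ above $v\mid q$. Locally, the image of $o$ in the cohomology of $W\otimes I$ is the class of the extension
\[
0\to W\otimes I\to X\to Kf_n\to0,
\]
where $X\subset W_R$ is the preimage of $Kf_n$. As $\gl_{27}/\g$ is a direct summand of $W$, it is enough to show that $X$ is de Rham.

Let $D=D_{\mathrm{rig}}(W_R)$. Place the $i$th step of the triangulation of $V_R$ in degree $\langle\xi_{v,i},\mu_v\rangle$. This induces an increasing filtration $D_{\leq d}$ on $D$. Its graded piece in degree $d$ is a direct sum of modules $\cR_R(\delta_e)$, one for each cubic monomial $e$ whose $T$-weight $\beta$ satisfies $\langle\beta,\mu_v\rangle=d$. There are two kinds of summand.
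\begin{itemize}
\item If $\beta\neq0$, then $\delta_e$ reduces to $\beta\circ\delta_v$. By \eqref{eq:vanish} and d\'evissage, $H^0(\cR_{R/I}(\delta_e))=0$.
\item If $\beta=0$, then $\delta_e$ is trivial on $\Z_q^\times$, \emph{because the weight lies in $\cW_G$}. So $\cR_R(\delta_e)$ is de Rham, with all weights equal to $0$.
\end{itemize}
Put $D'=D_{\leq-1}$, and let $D''\subset D_{\leq0}$ be the preimage of the summands with $\beta=0$. Both $D'$ and $D/D''$ are successive extensions of summands of the first kind. Therefore $f_n$ lies in $H^0(D''/ID'')$, and its image in $(D''/D')\otimes_RR/I$ is non-zero.

Let $X''\subset D''$ be the preimage of $\cR f_n$. It is an extension of $\cR$ by $ID''$, and $X''\cap D'=ID'$. The quotient $X''/ID'$ embeds in $D''/D'$, so it is de Rham. It is an extension of $\cR$ by $I(D''/D')$, so its weights are $0$. The submodule $ID'$ is contained in $D_{\mathrm{rig}}(W)\otimes I$, so it is de Rham, and its weights are negative. By (D2), $X''$ is de Rham. Finally, $D_{\mathrm{rig}}(X)$ is the pushout of $X''$ along $ID''\to ID$, so $X$ is de Rham. Thus $o=0$.

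In the limit we obtain a $G_{F_1}$-invariant form $\hat f\in O(\widehat\cO_{U,x_0})$ lifting $f$. Since $W^G=Kf$, every $G_{F_1}$-invariant form over $\widehat\cO_{U,x_0}$ is a multiple of $\hat f$. The invariants in $W\otimes\cO(U)$ are cut out by finitely many linear equations, so their formation commutes with completion. Hence there is an invariant form $f_U$ over $\cO(U)$ with value $f$ at $x_0$, and it is a unit multiple of $\hat f$.

The map $\cO(U)\to\widehat\cO_{U,x_0}$ is injective, so $f_U$ maps $U$ into the closure of $O$. After shrinking $U$, it maps $U$ into $O$. Lastly, $\tilde\gamma$ multiplies $f_U$ by a scalar which has square $1$ and equals $1$ at $x_0$. So $f_U$ is fixed by all of $G_F$.
\end{proof}

\subsection{Specialization}
Let $\omega$ be the Teichm\"uller character. As $\chi_v$ is tame, there is $\nu_v\in X_*(T)$ with $\chi_v(u)=\nu_v(\omega(u))^{-1}$ for $u\in\Z_q^\times$. After adding a large multiple of $(q-1)\mu_v$ to $\nu_v$, we may assume that the integers $\langle\xi_{v,i},\nu_v\rangle$ are strictly increasing. Since $u^{q^n}\to\omega(u)$, the algebraic weights
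\[
u\mapsto(\mu_v+q^n\nu_v)(u)^{-1}
\]
converge to $\kappa(x_0)$ in $\cW_G$. For large $n$ they are the weights of points $x_n\in U$ converging to $x_0$. Let $r_n$ be the specialization of $r_U$ at $x_n$, and assume from now on that $n$ is large.

The differences $h_{i+1}-h_i$ at $x_n$ tend to infinity, while the valuations of the $\delta_i(q)$ are eventually constant. By (E2), the point $x_n$ is classical. Since $r_n|_{G_{F_1}}$ is irreducible, it comes from a cusp form over $F_1$. The representations $r_n^c$ and $r_n^\vee$ agree on $G_{F_1}$, so they differ at most by a quadratic twist. They have odd dimension and trivial determinant, so they are isomorphic. By \cite[Lemma 2.2.2]{BLGGT}, $r_n$ comes from a cusp form $\pi_n$ over $F$. The $\pi_n$ have different weights, so there are infinitely many of them.

Above $q$, the Weil--Deligne representation of $r_n$ is a successive extension of the unramified characters $u^{h_i}\delta_i(u)$. The valuations of their values at $q$ differ by more than $1$, so $N=0$. Thus $\pi_n$ is unramified above $q$.

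Let $w\nmid q$ and $g\in I_{F_w}$. The eigenvalues of $r_U(g)$ are roots of unity at every point, so its characteristic polynomial is constant on $U$. There are three cases to consider.
\begin{itemize}
\item If $\pi$ is unramified at $w$, then $r_U|_{G_{F_1}}$ is unramified above $w$. So $r_n(g)$ is unipotent of order at most two, and is trivial.
\item If $w\mid v_0$, then inertia acts unipotently, and the open condition $(r_U(g)-1)^{16}\neq0$ holds at $x_n$ for a suitable $g$. So $\pi_n$ is principal at $w$.
\item If $w\mid q'$ and $\pi$ is very regular at $q'$, then wild inertia acts trivially in $r_n$. A generator of tame inertia acts by a very regular element of order dividing $q'-1$, so it commutes with Frobenius. Hence $\pi_n$ is very regular at $q'$.
\end{itemize}
By Proposition~\ref{prop:cubic} and Lemma~\ref{lem:dynkin}, the monodromy group of $r_n$ is $G$. Proposition~\ref{prop:lambda}(1) gives the same at every $\lambda$. This proves Theorem~\ref{thm:kill}. \qed

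\section{Complements}\label{sec:comp}

It remains to justify the statements about cohomology in Theorems~\ref{thm:main} and~\ref{thm:levelone}. The argument of \cite[\S5]{BCE}, which uses Shin's description of the cohomology of compact unitary Shimura varieties, proves the following. Suppose that $r_\lambda\colon G_F\to G(\Qbar_l)$ has Zariski dense image and comes from a cusp form over some CM extension of $F$. Then $r_\lambda$ is a subrepresentation of $H^i(X_{\overline F},\Qbar_l(j))$ for a smooth projective $X/F$ and some $i,j$. Our representations satisfy these hypotheses whenever $H_\lambda=G$, so the proofs of both theorems are complete.

The application to the inverse Galois problem in \cite[\S6]{BCE} can now be made with a single ramified rational prime. Write $E_6^{\mathrm{sc}}(\F_l)$ for $G(\F_l)$.

\begin{corr}
Let $F$ be as in Theorem~\ref{thm:levelone}, for example any imaginary quadratic field. For a set of primes $l$ of positive density, there is a Galois extension of $F$ with group $E_6^{\mathrm{sc}}(\F_l)$ which is unramified outside $l$.
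\end{corr}

\begin{proof}
Take $\pi$ as in Theorem~\ref{thm:levelone}, and enlarge $M$ so that each $r_\lambda$ is defined over $M_\lambda$ \cite[Lemma 5.3.1]{BLGGT}. Apply Larsen's maximality theorem \cite[Theorem 3.17]{Lar} to the system $\bigoplus_{\lambda\mid l}r_\lambda$. For a set of relative density one among the primes $l$ split in $M$, it shows that $r_\lambda(G_F)$ is a hyperspecial subgroup of the $\Q_l$-points of the simply connected group $H_\lambda$. The group $H_\lambda$ is then unramified. It is an inner form, because its $27$-dimensional representation is defined over $\Q_l$, so it is split. Hence $r_\lambda(G_F)\simeq G(\Z_l)$ has $G(\F_l)$ as a quotient, and $r_\lambda$ is unramified outside $l$.
\end{proof}

\end{document}
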